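\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmC}{Theorem \ref{cremer}}
\newtheorem*{thmS}{Theorem \ref{siegel}}
\newtheorem*{thmQ}{Theorem \ref{quadratic}}

\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\Ga}{\Gamma}
\newcommand{\imp}{\operatorname{Imp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{Monotone images of Cremer and Siegel Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
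We show that the Julia set of a quadratic polynomial with a fixed Cremer
point is arcwise connected, and that each of its non-degenerate monotone
images contains uncountably many pairwise disjoint arcs. A quadratic Julia
set with a fixed Siegel disk always maps monotonically onto the locally
connected model prescribed by the rotation number. This map is a
homeomorphism exactly when the disk is bounded by a Jordan curve through
the critical point. As a result we find all connected quadratic Julia sets
with no non-degenerate locally connected monotone image.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a polynomial whose Julia set $J$ is connected. When $J$ is
locally connected, the landing pattern of external rays presents it as a
quotient of the circle. In general one looks for such a quotient among the
images of $J$ under \emph{monotone} maps, that is, continuous maps with
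connected fibers. Kiwi \cite{kiwi} constructed a non-degenerate locally
connected monotone image whenever $P$ has neither Cremer nor Siegel cycles.
Blokh and Oversteegen \cite{bo10} proved that no such image exists for a
\emph{basic Cremer polynomial}, a quadratic polynomial with a fixed Cremer
point; see \cite{bo09} for an extension to higher degrees.

Later Blokh, Curry and Oversteegen \cite{bco} showed that among the
monotone maps of $J$ onto locally connected continua there is a
\emph{finest} one, through which all the others factor. They also gave a
criterion for it to be non-constant. In the presence of a Siegel disk the
criterion involves a hypothesis on impressions (a ``Siegel
configuration''), so it does not tell which Siegel Julia sets collapse. We
settle the question in degree two. We also strengthen the theorem of
\cite{bo10} to a statement about all monotone images.

A continuum is \emph{hereditarily unicoherent} if any two of its
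subcontinua have connected intersection. If it is also arcwise connected,
it is a \emph{dendroid}. A continuum is \emph{Suslinian} if every family of
pairwise disjoint non-degenerate subcontinua in it is countable.

\begin{thmC}
The Julia set $J$ of a basic Cremer polynomial is a dendroid. If
$\ph:J\to A$ is a monotone map onto a non-degenerate continuum, then $A$ is
a dendroid containing uncountably many arcs which share an endpoint and are
otherwise disjoint. In particular, $A$ is neither Suslinian nor locally
connected.
\end{thmC}

Thus, in the theorem of \cite{bo10} ``locally connected'' can be replaced
by ``Suslinian'', but never by ``arcwise connected''.

Let $\si$ be the doubling map of $S^1=\R/\Z$. For an irrational $\ta$ let
$F$ be the $\si$-invariant Cantor set with rotation number $\ta$ \cite{bs}.
It contains exactly one pair of antipodal angles $\al,\be$. Write
$s\sim_\ta t$ if $s=t$, or if there is $k\ge0$ such that
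$\si^k\{s,t\}=\{\al,\be\}$ and for each $i<k$ the angles $\si^i(s),\si^i(t)$
lie in the same component of $S^1\sm\{\al,\be\}$. The classes of $\sim_\ta$
have at most two points.

\begin{thmS}
Let a quadratic polynomial have a fixed Siegel disk $Z$ with rotation
number $\ta$. The impressions of two angles $s,t$ meet if and only if
$s\sim_\ta t$. Sending each impression to the class of its angle gives the
finest monotone map of $J$ onto a locally connected continuum,
$m:J\to S^1/{\sim_\ta}$. The set $J$ is locally connected (equivalently,
$m$ is a homeomorphism) if and only if $\partial Z$ is a Jordan curve
containing the critical point.
\end{thmS}

\begin{thmQ}
Let $P$ be a quadratic polynomial with connected Julia set $J$. All
monotone maps of $J$ onto locally connected continua are constant if and
only if finitely many (possibly zero) satellite renormalizations turn $P$
into a basic Cremer polynomial.
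\end{thmQ}

Local connectivity in the Siegel case was proved by Petersen \cite{pet} for
$\ta$ of bounded type and by Petersen and Zakeri \cite{pz} for almost all
$\ta$. By Theorem~\ref{siegel} and \cite{che,sy}, for $\ta$ of sufficiently
high type it holds exactly when $\ta$ is a Herman number. Combined with
\cite{her} and with the Jordan property of quadratic Siegel disks obtained
in the preprint \cite{jb}, our theorem gives it for every Herman number.

All three results rest on Theorem~\ref{impr}: for \emph{every} irrational
$\ta$, \emph{every} angle whose orbit misses $F$ has a degenerate
impression. In the Cremer case, degeneracy for almost all angles was known
for some $\ta$ from \cite{bbco}. For all Cremer $\ta$ it follows from
\cite{bo06} and the recent work of Gao, Huang and Peng \cite{ghp}, who
found degenerate impressions for angles in $F$.

We rely on the Mother Hedgehog of Dudko and Lyubich \cite{dl} and on the
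bounds of Dudko and Lim \cite{dli}. These are preprints, and what we take
from them is stated in Theorems~\ref{hedgehog} and~\ref{bounds}.
Uniformizing the complement of a hedgehog is an idea of P\'erez-Marco
\cite{pm}. The pieces $Y_n$ below are modeled on those of Petersen
\cite{pet}, and spreading control of them along orbits follows the plan of
\cite{pet,yam}. Lemma~\ref{uniform} is akin to the butterfly bounds of
\cite{dll}. We do not solve the problem in higher degrees, where the
existence of Mother Hedgehogs is in general still conjectural \cite{dlz}.

\section{Main Theorems}

Write $P(z)=z^2+v$, and denote the critical point by $c=0$ and the filled
Julia set by $K$. The external ray of angle $t$ is $R_t$ and its impression
is $\imp(t)$. Impressions are continua which cover $J$, the set
$\{(t,z):z\in\imp(t)\}$ is closed, $P(\imp(t))=\imp(\si(t))$ and
$\imp(t+1/2)=-\imp(t)$.

Until Theorem~\ref{quadratic} we assume that $P$ has a fixed point $p$ with
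multiplier $e^{2\pi i\ta}$, where $\ta\in(0,1)$ is irrational. Let $q_n$ be
the denominators of the convergents of $\ta$. Let $\ta_j$ be obtained from
$\ta$ by replacing all partial quotients after the $j$-th by $1$. The
corresponding polynomials $P_j$ converge to $P$; their Siegel disks are
denoted by $Z_j$.

The next result is \cite[Theorem 1.2 and \S1.2, (III), (VI)]{dl}. For the
proofs of items (III) and (VI), \cite{dl} refers to its companion paper on
sector renormalization.

\begin{theorem}\label{hedgehog}
The sets $\ol{Z_j}$ converge in the Hausdorff metric to a non-separating
continuum $H\ni p,c$, and $P:H\to H$ is a homeomorphism. The set $H$ is a
union of arcs $A_s$ emanating from $p$, indexed by a rotation invariant
subset of $\R/\Z$, pairwise disjoint away from $p$ and such that
$P(A_s)=A_{s+\ta}$. If $p$ is a Siegel point, then the interior of $H$ is
its Siegel disk.
\end{theorem}

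Note that $H\cap(-H)=\{c\}$. Set $c_k=(P|_H)^k(c)$ for $k\in\Z$, and
$H_\infty=\bigcup_{k\ge0}P^{-k}(H)$.

If $\ta$ is of bounded type, then $H=\ol Z$ is a closed quasidisk. In this
case the components of $P^{-k}(-\ol Z)$ are called \emph{bubbles of
generation $k$}. One of them, the \emph{primary} one, touches $\ol Z$ at
$c_{-k}$; the others miss $\ol Z$. For $n\ge1$ the points $c_{-k}$,
$0\le k<q_{n+1}$, cut $\partial Z$ into \emph{tiles of level $n$}. Parts
(a) and (b) below come from \cite[Theorem A]{dli}. Part (c) is
\cite[Theorem 3.2]{dli} in the form given in
\cite[Theorem 3.1(ii), Lemma 4.3(i)]{ghp}.

\begin{theorem}\label{bounds}
For $\ta$ of bounded type the following holds, with constants independent
of $\ta$, $k$ and $n$.
\begin{enumerate}
\item[(a)] In the hyperbolic metric of $\C\sm\ol Z$, the primary bubble of
generation $k$ lies within bounded distance of the geodesic from $\infty$
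to $c_{-k}$, and all non-primary bubbles have bounded diameter.
\item[(b)] The primary bubble of generation $k$ lies in a quasidisk of
bounded dilatation whose $P^k$-image misses $Z$ and has bounded Euclidean
diameter.
\item[(c)] With respect to harmonic measure from $\infty$, a tile of level
$n$ is comparable to the adjacent tiles of level $n$, to the tiles of level
$n+1$ at its ends, and to each shorter arc $[z,P^{q_n}(z)]$ of $\partial Z$
which overlaps it.
\end{enumerate}
\end{theorem}

Our first task is to carry these bounds over to an arbitrary $\ta$. We work
in the upper half-plane $\HH$. Distances, diameters and lengths of curves
in $\HH$ are hyperbolic, while ``bounded set'' has its Euclidean meaning.
The closed $r$-neighborhood of $X$ is $N_r(X)$, and the \emph{height} of
$X$ is $\sup_X\im z$. Put $V=\{iy:0<y\le1\}$. By $(x,y)$ we mean the open
interval with endpoints $x,y$, in either order. For an interval $I$ let
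$D(I)$ be the half-disk with diameter $I$, closed in $\HH$. We use three
elementary facts freely:
\begin{itemize}
\item holomorphic self-maps of $\HH$ do not increase distances;
\item if such a map extends continuously to $I$ and sends it to an interval
$I'$, then it sends $D(I)$ into $D(I')$;
\item an ideal triangle lies in the $1$-neighborhood of any two of its
sides; so if a point cuts $I$ into $I'$ and $I''$, then
$D(I)\subset N_1(D(I')\cup D(I''))$.
\end{itemize}
The letter $C$ stands for various constants which depend only on $\ta$.

Let $\Psi_j$ map the exterior of the unit disk conformally onto
$\C\sm\ol{Z_j}$ with $\Psi_j(1)=c$, and put
$\pi_j(z)=\Psi_j(e^{2\pi i\bar z})$. The map $P_j|_{\partial Z_j}$ lifts to
a homeomorphism $G_j$ of $\R$ with $u_j=G_j(0)\in(0,1)$. We have
$G_j(h_j(s))=h_j(s+\ta_j)$ for an increasing lift $h_j$ of a circle
homeomorphism with $h_j(0)=0$. Let $B_j$ be the lift of $-\ol{Z_j}$ which
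contains $0$. The inverse of $P_j$ lifts to a conformal isomorphism
$\Ga_j:\HH\to\HH\sm(B_j+\Z)$. We choose the lift which equals $G_j^{-1}$ on
$(u_j,u_j+1)$. It maps $(u_j-1,u_j)$ into $B_j\sm\{0\}$.

By Theorem~\ref{bounds}(c) the harmonic measure of a tile of level $n$ is
bounded below in terms of $q_{n+1}$. It also tends to $0$ uniformly as
$n\to\infty$, because a tile is subdivided within two levels and both end
subtiles take a definite share of it. Hence the maps $h_j$ and $h_j^{-1}$
are equicontinuous. Extend $\Ga_j$ by reflection across $(u_j,u_j+1)$. By
the theorems of Carath\'eodory and Montel we may pass to a subsequence along
which $\pi_j,h_j,G_j,u_j,\Ga_j$ converge to $\pi,h,G,u,\Ga$. Here
$\pi:\HH\to\C\sm H$ is a covering with deck group $\Z$, the homeomorphism
$h$ conjugates the translation by $\ta$ to $G$, and $\Ga:\HH\to\HH$ is
univalent with
\[
P\circ\pi\circ\Ga=\pi,\qquad \Ga(z+2)=\Ga(z)+1 .
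\]
The map $\Ga$ extends analytically across $\Omega=(u,u+1)+2\Z$ and equals
$G^{-1}$ on $(u,u+1)$.

Let $x_k=h(s)$, where $s\equiv k\ta \pmod 1$ and $|s|<1/2$. Thus
$x_k\equiv G^k(0)\pmod1$. The points of $x_{-k}+\Z$, $k\ge0$, are called
\emph{precritical}. Put $a_n=x_{-q_n}$ and $b_n=x_{q_n}$.

A \emph{branch of length $k\ge0$} is a composition of $k$ copies of $\Ga$
and any number of integer translations. It \emph{follows} a subset of $\R$
if, when it is applied to this subset, every argument of $\Ga$ lies in
$\Omega$. If a point or an interval misses $\{x_1,\dots,x_k\}+\Z$, then a
branch of length $k$ which follows it exists and is unique up to adding an
integer. A branch which follows an interval $I$ is univalent on
$(\C\sm\R)\cup I$.

\begin{lemma}\label{model}
Let $\Phi$ be a branch of length $k$ which follows $0$.
\begin{enumerate}
\item $\Phi(V)\subset N_C(\Phi(0)+V)$.
\item $\Ga(D(u-1,u))\subset N_C(V)$.
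\item If $\Phi(0)\in(u-1,u)$, then $\Ga\Phi(V)$ has diameter at most $C$
and lies in $N_C(V)$.
\item $\sup_{z\in V}|\pi\Phi(z)-c_{-k}|\to0$ as $k\to\infty$. In
particular, the height of $\Phi(V)$ tends to $0$.
\item For each $r$ there is $\lambda<1$ such that the hyperbolic norm of
$\Ga'(z)$ is at most $\lambda$ whenever $\Ga(z)\in N_r(V+\Z)$.
\item For $n\ge2$ the following numbers are comparable, uniformly in $n$:
\[
|a_n|,\ |b_n|,\ |b_{n-1}|,\ |a_n-b_{n+1}|,\ |a_n-x_{q_{n+1}-q_n}|,\
|b_{n-1}-x_{q_{n-1}+q_n}| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $\Ga_j$-image $\gamma_j$ of the vertical line over $G_j(1/2)$ joins
$1/2$ to infinity, and $B_j$ lies between $\gamma_j-1$ and $\gamma_j$. These
curves converge, and the heights of the $B_j$ are bounded. So the $B_j$ are
uniformly bounded and stay away from the non-zero integers. The same curves
show that the $\Ga_j$ are uniformly bounded on bounded sets. By
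Theorem~\ref{bounds}(a) we get $B_j\sm\{0\}\subset N_C(V)$. Since
$-H\not\subset H$, the heights of the connected sets $B_j$ are also bounded
below, so $V\subset N_C(B_j\sm\{0\})$.

We may assume that $B_j$ converges to a continuum $B$. It satisfies the
same two inclusions, and $\pi^{-1}(-H)=(B\sm\{0\})+\Z$. The map $\Ga$ omits
this set. Under the hypothesis of (5) it therefore omits a point within
distance $r+C$ of $\Ga(z)$, and the Schwarz lemma gives (5).

For some $\e>0$ the positive harmonic functions $\arg\Ga_j$ and
$\arg(-1/\Ga_j)$ are at least $\e$ on $(u_j-1,u_j)$. Hence they are at least
$\e/2$ on $D(u_j-1,u_j)$. In the limit we obtain (2).

Let $\Phi_j$ be the composition defining $\Phi$, with $\Ga_j$ in place of
$\Ga$. For large $j$ the set $\Phi_j(B_j)$ is a lift of the primary bubble
of generation $k$, and $\Phi_j(V)$ lies within distance $C$ of it. Let
$\delta_k$ be the upper limit, as $j\to\infty$, of the Euclidean diameters
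of these bubbles. By the Koebe theorem, (4) will follow if $\delta_k\to0$.

A quasidisk of bounded dilatation contains a round disk of comparable
diameter. So Theorem~\ref{bounds}(b) and the Hurwitz theorem give an open
disk $U_k$ of radius $\delta_k/C$ such that $P^k(U_k)$ misses
$H\cup\{|z|>R\}$, where $R$ is large and independent of $k$. The sets
$P^{-k}(H\cup\{|z|>R\})$ increase with $k$, and their union is dense in
$\C$. Hence $\delta_k\to0$, which proves (4).

Theorem~\ref{bounds}(a) gives in the limit the inclusion (1) and the
diameter bound in (3), both after projection to $\HH/\Z$. Let us lift them.
For large $k$ the connected set $\Phi(V)$ has small height by (4), so it
stays near one vertical line only. For each of the remaining $k$, (1) holds
because $\Phi$ is conformal at $0$. Now the connected set $\Ga\Phi(V)$ in
(3) lies in a fixed bounded set, by (1). If it comes close enough to $\R$,
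then its projection lies in an embedded ball of bounded radius, which
lifts. Otherwise it lies in a fixed compact subset of $\HH$. In both cases
its diameter is bounded, and it meets $N_C(V)$ by (2). This proves (3).

Finally, Theorem~\ref{bounds}(c) passes to the limit, with harmonic measure
becoming length in $\R$. Let $l_m=\dist(q_m\ta,\Z)$, and let $h(s)$ be an
endpoint of a tile of level $n$. It follows from (c) that this tile is
comparable to $h(I)$ whenever $n\le m\le n+2$, $|I|=l_m$ and
$\dist(s,I)\le l_m$. We get (6) by applying this at $0$, at the endpoint
$a_n$ of the tile $(0,a_n)$ of level $n$, and at the endpoint
$x_{q_{n-1}-q_n}$ of the tile $(0,x_{q_{n-1}-q_n})$ of level $n-1$. For the
fourth number we use $l_n-l_{n+1}\ge l_{n+2}$.
\end{proof}

Next we cut the basin of infinity into pieces. The B\"ottcher
parameterization lifts to a conformal isomorphism
$\chi:\HH\to\pi^{-1}(\C\sm K)$ such that $\chi(\zeta+1)=\chi(\zeta)+1$ and
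$\pi\chi$ maps the vertical line over $t$ onto $R_t$. After precomposing
with an integer translation we have $\Ga(\chi(\zeta))=\chi(\zeta/2)$. A
\emph{piece of depth $d\ge0$} is a set
\[
\chi\bigl(\{\,j2^{-d}<\re\zeta<(j+1)2^{-d},\ 0<\im\zeta<2^{-d}\}\bigr),
\qquad j\in\Z .
\]
Let $Y$ be the piece with $d=j=0$. The map $\Ga$ is a bijection from pieces
of depth $d$ to pieces of depth $d+1$.

We define \emph{rooted} pieces and their \emph{bases} inductively. The
piece $Y+j$ is rooted with base $(j,j+1)$. Let $W$ be rooted with base $I$.
If $I$ meets $\Omega$, then $\Ga(W)$ is rooted with base
$\Ga(I\cap\Omega)$. If not, we call $\Ga(W)$ \emph{detached}. Thus, the
pieces which are not rooted are the detached ones and their images under
iterates of $\Ga$.

Induction on the depth gives two properties. First, the bases of depth $d$
are the components of $\R\sm(\{x_0,x_{-1},\dots,x_{-d}\}+\Z)$, each
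occurring once. Second, a piece which contains a rooted piece $W$ is
rooted, and its base contains that of $W$. Consequently, \emph{a rooted
piece $W$ lies in every rooted piece of no greater depth whose base
contains the base of $W$}.

\begin{lemma}\label{finite}
Each rooted piece with base $I$ lies in $N_r(D(I))$ for some $r$. Each
detached piece lies in $N_r(V+j)$ for some $r$ and some $j\in\Z$.
\end{lemma}

\begin{proof}
We begin with $Y$. The ray $R_0$ lands at a fixed point other than $p$. By
Theorem~\ref{hedgehog} this point is not in $H$. So the curve $\chi(i\R_+)$
lands at a fixed point $w\in\HH$ of $\Ga$, and $\Ga^k\to w$ locally
uniformly. The continua $\Ga_j(B_j)$ touch $B_j$, and by
Theorem~\ref{bounds}(a) they stay in a compact part of $\HH$. Let $B'$ be
one of their limits. Then $B'$ meets $B\sm\{0\}$ and contains
$\Ga(B\sm\{0\})$, and $\pi(B')\subset K$. Hence
\[
S=B\cup\bigcup_{k\ge0}\Ga^k(B')\cup\{w\}\cup\chi(i\R_+)
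\]
is a closed connected set which joins $0$ to infinity inside a cone
$\{|\re z|\le C\im z\}$. The domain $\chi(\{0<\re\zeta<1\})$ misses $S$ and
$S+1$ and lies between them. As $Y$ has finite height, it lies within
finite distance of $D(0,1)$.

Now let $W$ be rooted with base $I$, and assume the claim for $W$. The
interval $I$ contains at most one point of $u+\Z$. Apart from this point it
consists of $I'=I\cap\Omega$ and an interval $I''\subset(u-1,u)+2j$, one of
which may be empty. We have $\Ga(D(I'))\subset D(\Ga(I'))$, and
$\Ga(D(I''))\subset N_C(V+j)$ by Lemma~\ref{model}(2). If both intervals
are non-empty, then $j$ is an endpoint of $\Ga(I')$, so $V+j$ lies within
finite distance of $D(\Ga(I'))$. In all cases the claim for $\Ga(W)$
follows.
\end{proof}

For one sequence of pieces we need a uniform estimate. For $n\ge2$ set
$I_n=(0,a_n)$ and $L_n=(b_{n+1},a_n)$. Recall the combinatorics of a
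rotation, where everything is taken modulo $1$.
\begin{itemize}
\item The points $0,b_{n+1},a_n,b_{n-1}$ come in this order on one side of
$0$, and the side alternates with $n$.
\item The interval $(b_n,b_{n-1})$ contains no $x_k$ with $1\le k\le q_n$.
The interval $(b_n,x_{q_{n+1}-q_n})\supset I_n$ contains none with
$1\le k<q_{n+1}$.
\item The intervals $G^{-k}(I_n)$, $0\le k<q_{n+1}$, together with
$G^{-k}(I_{n+1})$, $0\le k<q_n$, tile the circle.
\end{itemize}

Let $\Phi_n$ be the branch of length $q_n$ which follows $(b_n,b_{n-1})$
and sends $0$ to $a_n$. All steps of $\Phi_{n+1}$ but the last follow the
whole of $I_n$. At the last step the image of $(0,b_{n+1})$ lies in
$\Omega$ and goes onto $I_{n+1}$, while the image of $L_n$ lies in the
adjacent gap of $\Omega$. So by Lemma~\ref{model}(2)
\begin{equation}\label{jump}
\Phi_{n+1}(D(0,b_{n+1}))\subset D(I_{n+1}),\qquad
\Phi_{n+1}(D(L_n))\subset N_C(V).
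\end{equation}
Let $Y_2$ be the rooted piece of depth $q_2$ with base $I_2$, and put
$Y_{n+1}=\Phi_{n+1}(Y_n)$. Then $Y_n$ is rooted with base $I_n$, and
$Y_{n+2}\subset Y_n$.

\begin{lemma}\label{uniform}
There is $C$ such that $Y_n\subset N_C(V\cup D(I_n))$ for all $n\ge2$.
\end{lemma}

\begin{proof}
Let $\Sigma_n=\{z:\re z\in\ol{I_n},\ 0<\im z\le1\}$. Since ideal triangles
are thin,
\[
\Sigma_n\subset N_C\bigl(V\cup D(0,b_{n+1})\cup D(L_n)\bigr).
\]
Let $e_n$ be the least number with $Y_n\subset N_{e_n}(\Sigma_n)$; it is
finite by Lemma~\ref{finite}. It suffices to bound $e_n$. By the last
inclusion, \eqref{jump} and Lemma~\ref{model}(1),
\begin{equation}\label{core}
\Phi_{n+1}(\Sigma_n)\subset N_C(\Sigma_{n+1}).
\end{equation}

First we find regions which the pieces avoid. Each $Y_n$ lies in $Y$ or in
$Y-1$. So by Lemma~\ref{finite} these pieces are uniformly bounded, and
$Y_n$ misses a sector of definite angle at $0$ along the real half-axis
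which does not contain $I_n$.

For $m\ge4$ let $M_m=(a_m,b_{m-1})$. For $m=2,3$ let $M_m$ be the whole
half-line beyond $a_m$. We claim that for some $\e>0$ and all $m\ge2$
\begin{equation}\label{avoid}
z\in Y_m,\ \re z\in M_m\quad\Longrightarrow\quad\im z\ge\e|\re z-a_m|.
\end{equation}
For $m=2,3$ this follows from Lemma~\ref{finite}. Let $m\ge4$ and
$y=x_{q_{m-1}+q_m}$, so that $\Phi_m$ maps $(0,y)$ onto $M_m$. By
Lemma~\ref{model}(6), both components of $(b_m,b_{m-1})\sm[0,y]$ have length
at least $|y|/C$. Hence $\Phi_m$ has bounded distortion on $[0,y]$. For a
small fixed $\delta$ and any $s\in(0,y)$, the disk of radius $\delta|s|$
about $s$ lies in the domain of univalence of $\Phi_m$. It misses $Y_{m-1}$
by the previous paragraph. Its image therefore misses $Y_m$. By the Koebe
theorem this image contains the disk of radius $\e|\Phi_m(s)-a_m|$ about
$\Phi_m(s)$, which proves \eqref{avoid}.

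Now take $z\in Y_n$. Let $\ell$ be the vertical segment from $z$ up to the
point $z^*$ of height $\max\{\im z,\dist(\re z,I_n)\}$. Then
$z^*\in N_C(\Sigma_n)$, and the length of $\ell$ is at most $e_n$. Suppose
that $\ell$ is non-degenerate. There are two possibilities.

(1) The point $\re z$ lies in $M_n$, or on the side of $0$ opposite to
$I_n$. Then the length of $\ell$ is at most $C$, by \eqref{avoid} or by the
sector property.

(2) The point $\re z$ lies in $\ol{L_m}\cup M_m$ for some $m\le n-2$ of the
same parity as $n$. Then $z\in Y_m$, so \eqref{avoid} gives
$\im z\ge\e\dist(\re z,L_m)$. Also $\im z^*\le|\re z|\le C|L_m|$ by
Lemma~\ref{model}(6). Hence $\ell\subset N_C(D(L_m))$, and
$\Phi_{m+1}(\ell)\subset N_C(V)$ by \eqref{jump}. By Lemma~\ref{model}(5)
the length of $\Phi_{m+1}(\ell)$ is at most $\lambda e_n$, where
$\lambda<1$ does not depend on $m$, $n$ or $z$. Both $\Phi_{m+1}$ and
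$\Phi_{n+1}$ follow $0$, so the latter is obtained from the former by
applying a further branch. Thus the length of $\Phi_{n+1}(\ell)$ is at most
$\lambda e_n$ too.

Together with \eqref{core} this gives $e_{n+1}\le\lambda e_n+C$. So the
sequence $e_n$ is bounded.
\end{proof}

A \emph{nest} of $t\in\R$ is a sequence of pieces $W_0\supset W_1\supset
\cdots$, with $W_d$ of depth $d$, whose closed dyadic intervals contain
$t$. A dyadic number has two nests and any other number has one. The set
$\imp(t)$ is the union of the sets $\bigcap_d\ol{\pi(W_d)}$ over the nests
of $t$. The pieces $\Ga^{-k}(W_{d+k})$, $d\ge0$, form a nest of $2^kt$,
which we call the nest \emph{at time $k$}.

If all pieces of a nest are rooted, then the closures of their bases shrink
to a point $\xi(t)$, and $\xi(2t)\equiv G(\xi(t))\pmod1$. Since $G$ has no
fixed points modulo $1$, such a $t$ is not dyadic. Its binary digits record
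the visits of the $G$-orbit of $\xi(t)$ to the two bases $h(0,1-\ta)$ and
$h(1-\ta,1)$ of depth $1$. So the angles with rooted nests form exactly the
Cantor set $F$ \cite{bs}. The map $\xi:F\to\R/\Z$ takes each precritical
value twice and each other value once. The two angles sent to $0$ are the
halves of the angle sent to $u$, so they are $\al$ and $\be$.

For $x\in\R/\Z$ let $E(x)$ be the cluster set of $\pi$ at $x$. These sets
are the prime end impressions of $H$, and they cover $\partial H$.

\begin{theorem}\label{impr}
If the orbit of $t$ misses $F$, then $\imp(t)$ is a single point, which
does not belong to $H_\infty$. Otherwise $\imp(t)\subset H_\infty$. If
$t\in F$ and $\xi(t)$ is not precritical, then $\imp(t)\subset E(\xi(t))$.
\end{theorem}

\begin{proof}
Let $\mathcal Y_n$ be the family of all pieces $\Phi(Y_m)$, where
$m\in\{n,n+1\}$ and the branch $\Phi$ follows $I_m$. Such a branch has
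length less than $q_{m+1}$ and also follows $0$. The piece $\Phi(Y_m)$ is
rooted with base $\Phi(I_m)$. The closures of these bases cover $\R$, so
every sufficiently deep rooted piece lies in a member of $\mathcal Y_n$. By
Lemma~\ref{uniform},
\begin{equation}\label{member}
\Phi(Y_m)\subset N_C\bigl(\Phi(V)\cup D(\Phi(I_m))\bigr).
\end{equation}

Let $t\in F$ with $\xi(t)$ not precritical. For each $n$ the nest of $t$
includes a member $\Phi(Y_m)$ of $\mathcal Y_n$. As $n\to\infty$ its base
shrinks to $\xi(t)$. So $\Phi(0)\to\xi(t)$, which forces the length of
$\Phi$ to tend to infinity. By \eqref{member} and Lemma~\ref{model}(1),(4)
the pieces converge to $\xi(t)$ in the Euclidean metric. This proves the
last claim. The second claim follows, because every orbit in $F$ contains
an angle of this kind.

Now assume that the orbit of $t$ misses $F$, and fix a nest of $t$. Let
$d(k)<\infty$ be the least depth of a non-rooted piece in the nest at time
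$k$.

\smallskip
\emph{Claim 1. For some $r$ and infinitely many $k$, the nest at time $k$
has a piece in a set $N_r(V+j)$, $j\in\Z$.}

If $d(k)$ is bounded, then detached pieces of bounded depth occur at
infinitely many times. There are finitely many such pieces up to
translation, so Lemma~\ref{finite} applies.

Let $d(k)$ be unbounded. Given $k_0$, choose $n$ so that the depth of $Y_n$
exceeds $d(k_0)$. Then the nest at time $k_0$ includes no member of
$\mathcal Y_n$, but the nest at some later time does. So for some
$k\ge k_0$ the nest at time $k+1$ includes a member $W=\Phi(Y_m)$ such that
$\Ga(W)$ lies in no member.

We check that $\Ga(W)$ is not rooted. If $\Phi(I_m)\subset\Omega$, then
$\Ga(W)$ is itself a member. If $\Phi(I_m)$ contains a point of $u+\Z$,
then $\Phi$ has length $q_{m+1}-1$. In that case the base of $\Ga(W)$ is,
up to translation, either $I_{m+1}$ or $(0,x_{-q_m-q_{m+1}})\subset I_m$.
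So $\Ga(W)$ lies in a translate of $Y_{m+1}$ or $Y_m$. Since
$Y_{n+2}\subset Y_n$, it again lies in a member.

Hence $\Phi(I_m)\subset(u-1,u)+2j$ for some $j$. The precritical point
$\Phi(0)$ lies in the same open interval. By \eqref{member} and
Lemma~\ref{model}(2),(3) we get $\Ga(W)\subset N_C(V+j)$, as required.

\smallskip
\emph{Claim 2. For some $r'$ and infinitely many $k$, the nest at time $k$
has a piece of diameter at most $r'$ in $N_{r'}(V+\Z)$.}

Fix $k_0$. For $k>k_0$ and $j$ as in Claim 1 consider the branch
$\Phi(z)=\Ga^{k-k_0}(z+j)$. All deep pieces of the nest at time $k_0$ lie in
$N_r(\Phi(V))$. Suppose that all these branches follow $0$. Then the points
$\Phi(0)$ are distinct, so by Lemma~\ref{model}(1) the intersection of two
of the sets $N_r(\Phi(V))$ stays away from $\R$. But by
Lemma~\ref{model}(4) the heights of these sets tend to $0$, a
contradiction.

So one of the branches does not follow $0$. Apply Lemma~\ref{model}(3) at
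the first step where it fails to do so. This gives the required piece, with
$r'=2r+C$, at a time not less than $k_0$.

\smallskip
Let $k_1<\dots<k_N$ be times from Claim 2. Join two points of a deep piece
of the nest at time $k_N$ by a geodesic segment; its length is at most $r'$.
For $i<N$ the image of this segment under $\Ga^{k_N-k_i}$ lies in
$N_{2r'}(V+\Z)$. By Lemma~\ref{model}(5), its image under $\Ga^{k_N}$ has
length at most $\lambda^{N-1}r'$, with $\lambda<1$ independent of $N$.
Therefore the nest of $t$ shrinks to a point of $\HH$. Thus the connected
set $\imp(t)$ has at most two points, so it is one point, and this point is
not in $H$. The same holds for every $\si^k(t)$. Hence the point is not in
$H_\infty$.
\end{proof}

The last ingredient concerns $H$ alone.

\begin{lemma}\label{ends}
Each set $A_s\sm\{p\}$ meets at most one of the sets $E(x)$, $x\in\R/\Z$.
In particular, $E(x)\cap E(x')\subset\{p\}$ for $x\ne x'$.
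\end{lemma}

\begin{proof}
Call the $\pi$-image of the vertical line over $y$ the \emph{$H$-ray} at
$y$. Almost every $H$-ray lands at a point other than $p$. Choose such a
ray, with $y$ outside the full $G$-orbit of $\Z$, and let $z$ be its
landing point. Apply the branches which follow $y$. By the Lindel\"of
theorem, the $H$-ray at $G^{-k}(y)$ lands at $(P|_H)^{-k}(z)$. Extend this
ray to $p$ along the arc $A_s$ containing its landing point. We obtain
curves $\Lambda_k$ from $p$ to infinity. Different $k$ use different arcs,
so the curves are disjoint away from $p$.

The points $G^{-k}(y)$ are dense in $\R/\Z$. Given $x\ne x'$, take two of
them in each arc of $\R/\Z$ complementary to $\{x,x'\}$. The corresponding
curves cut the plane into four sectors, and $E(x)$, $E(x')$ lie in the
closures of two opposite ones. A connected set which avoids $p$ and meets
both closures meets at least two of the curves. However, $A_s\sm\{p\}$
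meets at most one.
\end{proof}

\begin{theorem}\label{cremer}
The Julia set $J$ of a basic Cremer polynomial is a dendroid. If
$\ph:J\to A$ is a monotone map onto a non-degenerate continuum, then $A$ is
a dendroid containing uncountably many arcs which share an endpoint and are
otherwise disjoint. In particular, $A$ is neither Suslinian nor locally
connected.
\end{theorem}

\begin{proof}
The continuum $J=K$ has empty interior and does not separate the plane, so
it is hereditarily unicoherent. By path lifting, the $P$-preimage of an
arcwise connected set containing $v$ is arcwise connected. Hence the sets
$P^{-k}(H)$ and $H_\infty$ are arcwise connected.

Let $z\in J\sm H_\infty$. By Theorem~\ref{impr}, $\{z\}=\imp(t)$ for some
$t$. The continua $X_n=\bigcup_{|s-t|\le1/n}\imp(s)$ decrease to $\{z\}$.
The iterated preimages of $F$ are dense, so we can choose
$w_n\in X_n\cap H_\infty$. By hereditary unicoherence, the arc from $w_n$ to
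$w_{n+1}$ in $H_\infty$ lies in $X_n$. These arcs form a path from $w_1$ to
$z$. Thus $J$ is a dendroid, and so is its monotone image $A$.

The non-separating continuum $-H$ contains no $c_k$ with $k\ge1$. Hence
each connected set $P^{-k}(H)$ is a finite union of homeomorphic copies of
$H$. Since $H_\infty$ is dense in $J$, the map $\ph$ is non-constant on one
of these copies. By hereditary unicoherence the restriction of $\ph$ to any
subcontinuum is monotone. So we get a non-constant map $\psi:H\to A$ with
connected fibers.

The set $U=\{z\in H:\psi(z)\ne\psi(p)\}$ is non-empty and open in
$H=\partial H$, so it has positive harmonic measure. Hence it meets $E(x)$
for uncountably many $x$. By Lemma~\ref{ends} it meets uncountably many arcs
$A_s$. Since $\psi|_{A_s}$ is monotone, the image of each of these arcs is
an arc with endpoint $\psi(p)$. A fiber of $\psi$ which meets two different
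arcs $A_s$ contains the arc between the points of intersection, and hence
contains $p$. So the images are disjoint away from $\psi(p)$, and $A$ is not
Suslinian. Finally, a locally connected dendroid is a dendrite, and
dendrites are Suslinian (see \cite[Chapter X]{nad}).
\end{proof}

\begin{theorem}\label{siegel}
Let a quadratic polynomial have a fixed Siegel disk $Z$ with rotation
number $\ta$. The impressions of two angles $s,t$ meet if and only if
$s\sim_\ta t$. Sending each impression to the class of its angle gives the
finest monotone map of $J$ onto a locally connected continuum,
$m:J\to S^1/{\sim_\ta}$. The set $J$ is locally connected (equivalently,
$m$ is a homeomorphism) if and only if $\partial Z$ is a Jordan curve
containing the critical point.
\end{theorem}

\begin{proof}
The map $P$ is a bijection of $\partial H=H\sm Z$. Every bounded Fatou
component eventually maps to $Z$, so $\partial H\subset J$. Since
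$p\notin\partial H$, Lemma~\ref{ends} shows that the sets $E(x)$ partition
$\partial H$. The equality $P(E(x))=E(G(x))$ holds for $x\ne0$ because $\Ga$
extends across $(u,u+1)$. By bijectivity it holds for $x=0$ too. Also
$c\in E(0)$, since the points of $-H$ near $c$ lift to points of $B$ near
$0$. We claim that
\begin{equation}\label{meet}
\imp(t)\cap H\ne\emptyset\quad\Longrightarrow\quad
t\in F\ \text{ and }\ \imp(t)\cap H\subset E(\xi(t)).
\end{equation}

Let $W$ be rooted with base $I$. By Lemma~\ref{finite},
$\ol{\pi(W)}\cap H\subset\bigcup_{x\in\ol I}E(x)$. This proves \eqref{meet}
for $t\in F$. Suppose that $\Ga(W)$ is detached and that
$w\in\ol{\pi\Ga(W)}\cap H$. Then $w\in E(0)$ by Lemma~\ref{finite}, so
$P(w)\in E(u)\cap\ol{\pi(W)}$. This is impossible, since $\ol I$ misses
$u+\Z$. As $H$ is invariant, the closure of the projection of every
non-rooted piece misses $H$. This completes the proof of \eqref{meet}.

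By Theorem~\ref{impr} and \eqref{meet} we have
$\imp(\si(\al))=E(u)\ni v$, and no other impression meets this set. Hence
$\imp(\al)$ and $\imp(\be)$ both contain $c$ and meet no other impression.
Their union with $R_\al\cup R_\be$ separates the rays, and hence the
impressions, of angles from different components of $S^1\sm\{\al,\be\}$. So
two distinct angles with intersecting impressions either are $\al,\be$ or
lie in one such component. In the latter case their images are again
distinct angles with intersecting impressions.

Let $s\ne t$ have intersecting impressions, and suppose that
$s\not\sim_\ta t$. By the above their orbits avoid $\al,\be$ and never
merge. If $\si^k(s)\in F$, then $\xi(\si^k(s))$ is not precritical, and
Theorem~\ref{impr} with \eqref{meet} gives $\si^k(s)=\si^k(t)$, a
contradiction. So both orbits miss $F$. Then for each $k$ the rays of
angles $\si^k(s),\si^k(t)$ land at a common point outside $H_\infty$.

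We finish as in \cite{bo10}. The four equally spaced angles of
$\si^{-1}\{\al,\be\}$ have impressions which lie in the connected set
$H_\infty$. So they are not separated by $\si^k(s),\si^k(t)$. Thus the
distance between $\si^k(s)$ and $\si^k(t)$ is always less than $1/4$, and
so it doubles at each step, a contradiction.

Conversely, the impressions of $\al$ and $\be$ meet. Suppose that those of
a pair $s\sim_\ta t$, $s\ne t$, share a point. Its two preimages lie in the
impressions of two antipodal pairs of halves of $s$ and $t$, and each pair
lies in one component of $S^1\sm\{\al,\be\}$. By induction, all equivalent
angles have intersecting impressions.

It follows that $\sim_\ta$ is closed and that $m$ is well defined, has a
closed graph and has connected fibers. So $m$ is a monotone map onto the
non-degenerate locally connected continuum $S^1/{\sim_\ta}$. Every monotone
map of $J$ onto a locally connected continuum is constant on impressions
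\cite[Section 3]{bco}, and so factors through $m$. In particular, $J$ is
locally connected if and only if $m$ is a homeomorphism.

It is classical that if $J$ is locally connected, then $\partial Z$ is a
Jordan curve containing $c$ \cite[\S18]{mil}. Assume now that $\partial Z$
is such a curve, so that all $c_{-k}$ lie in $\partial Z$. Let $w$ be the
landing point of the $H$-ray at a point $x$ which is not precritical. Such
points $w$ are dense in $\partial H$. As in the proof of Theorem~\ref{impr},
$x$ lies in arbitrarily short intervals $\Phi(I_n)$, where $\Phi$ follows
$I_n$ and has length $k\to\infty$. The branch $\Phi$ also follows
$(b_n,x_{q_{n+1}-q_n})$. By Lemma~\ref{model}(6) and the Koebe theorem, the
point $\Phi(i|a_n|)\in\Phi(V)$ lies within bounded distance of
$x+i|\Phi(I_n)|$. Hence its projection tends to $w$, and
Lemma~\ref{model}(4) gives $w\in\partial Z$.

Therefore $H=\ol Z$, and all $E(x)$ are points. By Theorem~\ref{impr} every
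impression is a point or is mapped to a point by an iterate of $P$. So all
impressions are degenerate and $J$ is locally connected.
\end{proof}

To treat all quadratic polynomials we use three known sufficient conditions
for a connected Julia set $J$ to have a non-degenerate locally connected
monotone image:
\begin{enumerate}
\item[(i)] $P$ has no Cremer or Siegel cycles \cite{kiwi};
\item[(ii)] $P$ has infinitely many bi-accessible periodic points
\cite{bco};
\item[(iii)] an iterate of $P$ has a polynomial-like restriction whose
Julia set is connected and has such an image \cite{bot}.
\end{enumerate}

\begin{theorem}\label{quadratic}
Let $P$ be a quadratic polynomial with connected Julia set $J$. All
monotone maps of $J$ onto locally connected continua are constant if and
only if finitely many (possibly zero) satellite renormalizations turn $P$
into a basic Cremer polynomial.
\end{theorem}

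\begin{proof}
Say that $J$ \emph{collapses} if all such maps are constant. By (i) we may
assume that $P$ has a Cremer or Siegel cycle. We use induction on its
period. Period one is covered by Theorems~\ref{cremer} and~\ref{siegel}.

If the period is greater than one, then $P$ is renormalizable (see
\cite{dh,mil2} for the facts about renormalization used here). Its first
renormalization is hybrid equivalent to a quadratic polynomial $Q$ with a
cycle of the same kind and of smaller period. If this renormalization is
primitive, then the parameter of $P$ lies in infinitely many wakes of
hyperbolic components. Then (ii) holds and $J$ does not collapse.

So let the renormalization be satellite. It suffices to show that $J$
collapses if and only if the Julia set $J_Q$ does. One direction is (iii).
Suppose that $J_Q$ collapses. By induction the cycle is Cremer, so $J$ is
hereditarily unicoherent. Let $\ph$ map $J$ monotonically onto a locally
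connected continuum $A$. Then $A$ is a dendrite, so all its subcontinua are
locally connected. The restrictions of $\ph$ to subcontinua are monotone.
Hence $\ph$ is constant on every homeomorphic copy of $J_Q$ in $J$.

The small Julia sets of the renormalization share a fixed point, so their
union $X$ is an invariant continuum containing $v$. Each $P^{-k}(X)$ is
therefore connected, and it is a finite union of copies of $J_Q$. Thus
$\ph$ is constant on the dense set $\bigcup_kP^{-k}(X)$, and so on $J$.
\end{proof}

\end{document}
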